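\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\title[The amoeba of a Dirac operator]{The amoeba of a planar Dirac operator and continuity of the density of states.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hT}{\hat T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The massless Dirac operator in the plane with an electric potential is linear over the
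quaternions. For periodic potentials we show that this forces the Ronkin function of the curve of
Floquet multipliers to satisfy a Monge-Amp\`ere inequality, whose total excess is a fixed multiple
of the mean square of the potential. It follows that, for a given mean square, a constant potential
has the longest Fermi curve and the smallest averaged determinant. These bounds do not depend on the
period. As a consequence the integrated density of states is continuous for every bounded stationary
potential, and log-H\"older continuous with exponent one under a weak regularity condition.
\end{abstract}

\maketitle

\section{Introduction.}

The two dimensional Dirac operator
\begin{equation}\label{eq:H}
H=\sigma_1D_1+\sigma_2D_2+V,\qquad D=-i\nabla,
\end{equation}
belongs to two quite different subjects. In physics it describes electrons in graphene, or on the
surface of a topological insulator, in an electric potential $V$. In geometry it gives the
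Weierstrass representation of a torus in $\R^3$, and $\int V^2$ is then the Willmore energy (see
\cite{Tai}). When $V$ is periodic both subjects lead to the complex curve of Floquet multipliers of
$H$. This curve is known to be asymptotic to that of the vacuum $V=0$ \cite{GriS,Sch,BohPP}, and the
spectrum of $H$ is absolutely continuous \cite{Dan,BirS}.

These results give no control which survives as the period grows, and this leaves two basic
questions open. The first is how long the Fermi curve can be, that is, how many Bloch waves can
propagate, for a potential of a given size. The second is whether bands can become flat in the
limit, that is, whether the integrated density of states of a stationary potential can jump.

For Schr\"odinger operators the second question has a long history, and is on Simon's list of
problems \cite{Sim00}. Craig and Simon \cite{CraS1,CraS2} proved log-H\"older continuity on the line
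and on lattices. Bourgain and Klein \cite{BouK} treated $\R^2$ and $\R^3$, with a modulus of
continuity $(\log1/\eps)^{-1/4}$ in the plane. Their method needs a unique continuation estimate with
exponent less than $d/(d-1)$. For the Dirac equation with a general bounded potential the best
exponent is $2$ \cite{Cas}, so the method just fails when $d=2$. For non-periodic planar Dirac
operators the only continuity results I know are Wegner estimates, which need random variables with a
regular distribution (see, for example, \cite{BarCZ}).

This article answers both questions for \eqref{eq:H}. The idea is to use the quaternionic symmetry
of $H$ to study the \emph{amoeba} of the multiplier curve, which is its image under the map recording
the growth rate of a Floquet solution. Write $w$ for the mean of $|V|^2$. We show that:
\begin{enumerate}
\item for smooth periodic $V$ the amoeba is the whole plane, the Ronkin function $N$ of the curve
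satisfies $\det D^2N\geq1$, and the excess in this inequality has total mass $\pi w$
(Theorem \ref{thm:MA});
\item the Fermi curve has length at most $2\pi\sqrt w$, and the logarithm of the renormalised
determinant of $H$, averaged over quasi-momenta, is at least $\frac w4(\log w-1)$. Constant
potentials give equality in both (Corollary \ref{cor:det} and Theorem \ref{thm:fermi});
\item for every bounded real stationary $V$ the density of states measure $\nu$ has no atoms. If $V$
is H\"older continuous in mean square, or satisfies a weaker Dini condition, then
\[
\nu([E-\eps,E+\eps])\leq C/\log(1/\eps)
\]
locally uniformly in $E$ (Theorem \ref{thm:dos}).
\end{enumerate}
The third statement covers quasi-periodic and Bernoulli potentials, since nothing is assumed about
the law of $V$ beyond stationarity.

Three of the ingredients are borrowed. The formula for the Hessian of a Ronkin function, and the
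lower bound for its determinant over the amoeba, are due to Passare and Rullg\aa rd \cite{PasR}. They
have been applied to spectral curves of difference operators by Kenyon and Okounkov \cite{KenO} and
by Krichever \cite{Kri}. The parity argument which fills the amoeba is a version, for complex
quasi-momenta, of the exchange of Kramers partners found by Fu and Kane \cite{FuK} and used for Dirac
operators in \cite{NomKR}. The passage from a lower bound on a logarithmic potential to log-H\"older
continuity is that of Craig and Simon. The new step is to obtain this lower bound from the maximum
principle for the Monge-Amp\`ere operator.

There are two limitations. The argument needs the quaternionic structure, so it allows neither a mass
term nor a magnetic field. Also, for potentials which are merely bounded the modulus of continuity it
gives depends on $V$. Section \ref{subsec:comparison} comments on both.

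\section{The Floquet determinant.}

\subsection{The quaternionic structure.}
Let $\Lambda\subset\R^2$ be a lattice, let $\Gamma=\{\xi;\xi\cdot\Lambda\subset2\pi\Z\}$ be its dual,
and set $T=\R^2/\Lambda$, $\hT=\R^2/\Gamma$. Their areas satisfy $|T||\hT|=4\pi^2$. We put
$c=|T|/2\pi$, so that
\begin{equation}\label{eq:c}
c|\hT|/4\pi=1/2.
\end{equation}
We identify $\R^2$ with $\C$ and write $J$ for rotation through a right angle. A function on $T$ has
Fourier series $q=\sum_\Gamma\hat q_\kappa e^{i\kappa\cdot z}$ and mean $\langle q\rangle$.

For smooth $q,r:T\to\C$ and $p\in\C^2$ consider, on $L^2(T,\C^2)$, the operators
\[
H_0(p)=\sigma\cdot(D+p),\qquad H(p)=H_0(p)+\diag(q,r).
\]
The kernel of $H(p)$ corresponds to the Floquet solutions with multipliers $e^{ip\cdot\lambda}$,
$\lambda\in\Lambda$. We always write $p=k+ix$ with $k,x\in\R^2$, and also use the coordinates
\[
a=p_1+ip_2=k+Jx,\qquad b=p_1-ip_2=\overline{k-Jx}.
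\]
Then $H_0(p)=\left(\begin{smallmatrix}0&B\\A&0\end{smallmatrix}\right)$, where $A$ and $B$ multiply
$e^{i\xi\cdot z}$ by $\xi+a$ and $\bar\xi+b$ respectively. So $H_0(p)$ is invertible except on the
union of lines
\[
\Sigma_0=\{a\in\Gamma\}\cup\{\bar b\in\Gamma\}.
\]

We say the operator is \emph{quaternionic} when $q=V$ and $r=\bar V$ for some smooth $V:T\to\C$, and
then we set $w=\langle|V|^2\rangle$. This includes \eqref{eq:H} for real $V$. In the quaternionic
case the conjugate linear map $j(\psi_1,\psi_2)=(-\bar\psi_2,\bar\psi_1)$ satisfies
\begin{equation}\label{eq:j}
j^2=-1,\qquad jH(p)=H(-\bar p)j.
\end{equation}

\subsection{Construction of the determinant.}
Regularised determinants are a standard way to write an equation for a multiplier curve (cf.\
\cite{FelKT,Sch}). We need to keep track of both sign and normalisation, so we construct ours as a
limit of finite determinants. It diverges logarithmically, and the divergence is carried by the
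following sum.

\begin{lem}\label{lem:t}
The limit
\[
t(a,b)=\lim_{R\to\infty}\Big(\sum_{\xi\in\Gamma,\,|\xi|\leq R}\frac1{(\xi+a)(\bar\xi+b)}-c\log R\Big)
\]
exists off $\Sigma_0$ and does not change if the centre of the disc is moved. As $\gamma\to\infty$ in
$\Gamma$,
\[
t(a+\gamma,b)+c\log|\gamma|\to0.
\]
Both limits are locally uniform off $\Sigma_0$.
\end{lem}
\begin{proof}
The summand is $|\xi|^{-2}+O(|\xi|^{-3})$, and the disc contains $\frac c2R^2+O(R)$ lattice points.
So the limit exists. Moving the centre affects $O(R)$ terms, each of size $O(R^{-2})$.

Now replace $a$ by $a+\gamma$ and fix $L\geq2$. For $|\xi|>L|\gamma|$ the summand is
$|\xi|^{-2}+O(|\gamma||\xi|^{-3})$. These terms contribute $c\log(R/L|\gamma|)+O(1/L)+o(1)$. The
remaining terms form a Riemann sum, of mesh $1/|\gamma|$, for
\[
\frac1{|\hT|}\int_{|u|\leq L}\frac{d^2u}{(u+e)\bar u}=c\log L,\qquad e=\gamma/|\gamma|.
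\]
Indeed, the mean of the integrand over the circle $|u|=\rho$ is $0$ for $\rho<1$ and $\rho^{-2}$ for
$\rho>1$. The Riemann sums converge, because the terms within distance $\delta$ of the two
singularities contribute $O(\delta)+O(1/|\gamma|)$. Let $\gamma\to\infty$ and then $L\to\infty$.
\end{proof}

Fix $\xi_0\in\R^2$ and let $P=P_R$ be the projection onto the Fourier modes with
$|\xi-\xi_0|\leq R$. Determinants of compressed operators are taken on the range of $P$.

\begin{prop}\label{prop:det}
The limit
\begin{equation}\label{eq:Phi}
\Phi(p)=\lim_{R\to\infty}R^{c\langle qr\rangle}\,\frac{\det PH(p)P}{\det PH_0(p)P}
\end{equation}
exists locally uniformly off $\Sigma_0$ and is independent of $\xi_0$. It has the following
properties.
\begin{enumerate}
\item $\Phi$ is meromorphic and $\Gamma$-periodic, with at worst simple poles along the lines of
$\Sigma_0$.
\item Off $\Sigma_0$, $\Phi(p)=0$ if and only if $H(p)$ has a kernel.
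\item In the quaternionic case $\Phi(-\bar p)=\overline{\Phi(p)}$, and $\Phi(k+ix)\geq0$ off
$\Sigma_0$ whenever $2k\in\Gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
The quotient in \eqref{eq:Phi} equals $\det(1-M_R)$, where $M_R=PA^{-1}rPB^{-1}qP$. Since $A^{-1}$
and $B^{-1}$ lie in the Schatten class $S_4$, the operators $M_R$ converge in Hilbert-Schmidt norm to
$M=A^{-1}rB^{-1}q$. Moreover
\[
\tr M_R=\sum_\kappa\hat q_\kappa\hat r_{-\kappa}\sum_\xi\frac1{(\xi+a)(\bar\xi+\bar\kappa+b)},
\]
where the inner sum is over those $\xi$ for which $\xi$ and $\xi+\kappa$ both lie in the disc. By the
Cauchy-Schwarz inequality the inner sum is $O(\log R)$ uniformly in $\kappa$. For
$|\kappa|\leq\sqrt R$ it equals $c\log R+t(a-\kappa,b)+O(R^{-1/2})$. Since the Fourier coefficients
decay rapidly, the limit exists and
\begin{equation}\label{eq:det2}
\Phi=\det\nolimits_2(1-M)\,e^{-\Theta},\qquad
\Theta=\sum_\kappa\hat q_\kappa\hat r_{-\kappa}\,t(a-\kappa,b).
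\end{equation}
Here $\det_2$ is the regularised determinant, which is continuous in Hilbert-Schmidt norm and
vanishes exactly when $1-M$ is not invertible \cite[Ch.~9]{Sim05}. This gives (2) and independence of
$\xi_0$. Periodicity follows, because translating $p$ by an element of $\Gamma$ amounts to moving
$\xi_0$.

Take a small bidisc in the coordinates $(a,b)$, centred at a point of $\Sigma_0$. Let $\ell$ be the
product of the one or two linear functions defining $\Sigma_0$ there. After multiplication by $\ell$
the approximants in \eqref{eq:Phi} are holomorphic on the bidisc. They converge uniformly on its
distinguished boundary, hence inside it. This proves (1).

The symmetry in (3) follows from \eqref{eq:j} with $\xi_0=0$. If $2k\in\Gamma$, take $\xi_0=-k$. Then
$e^{ik\cdot z}\operatorname{ran}P$ is preserved by $j$, and both determinants in \eqref{eq:Phi} are
determinants of maps on this space which commute with $j$. The complex determinant of a quaternionic
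linear map is non-negative.
\end{proof}

From now until the end of section \ref{sec:comparison} the operator is quaternionic.

\begin{lem}\label{lem:far}
As $\gamma\to\infty$ in $\Gamma$, the functions $|\gamma|^{-cw}\Phi(a+\gamma,b)$ tend to $1$ locally
uniformly off $\Sigma_0$. The logarithms of their moduli tend to $0$ in $L^1_{\mathrm{loc}}(\C^2)$.
\end{lem}
\begin{proof}
Expand $r$ in its Fourier series. The square of the Hilbert-Schmidt norm of
$A^{-1}e^{i\kappa\cdot z}B^{-1}$ at $(a+\gamma,b)$ is
\[
\sum_\xi|\xi+\kappa+\gamma+a|^{-2}|\bar\xi+b|^{-2}.
\]
This is a convolution of two square summable sequences, so it is bounded and tends to $0$ as
$\gamma\to\infty$. Since $\sum|\hat r_\kappa|<\infty$, we get $\det_2(1-M)\to1$.

By Lemma \ref{lem:t}, $t(a+\gamma-\kappa,b)+c\log|\gamma|$ tends to $0$ for each $\kappa$ and is
$O(\log(2+|\kappa|))$ uniformly in $\gamma\neq0$. Hence $\Theta+cw\log|\gamma|\to0$, and
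\eqref{eq:det2} gives the first claim.

On a bidisc as in the previous proof, the holomorphic functions
$\ell\,|\gamma|^{-cw}\Phi(a+\gamma,b)$ therefore converge uniformly to $\ell$. The logarithms of their
moduli are subharmonic, uniformly bounded above, and converge almost everywhere to $\log|\ell|$. By
the compactness theorem for subharmonic functions \cite[Thm 4.1.9]{Hor} they converge in
$L^1_{\mathrm{loc}}$.
\end{proof}

In particular, $\Phi$ is not identically zero. We define
\begin{equation}\label{eq:phi}
\varphi(x)=\frac1{4\pi}\int_{\hT}\log|\Phi(k+ix)|\,dk,
\end{equation}
and we call $F=\{k\in\hT;\ker H(k)\neq0\}$ the \emph{Fermi curve}. A non-zero holomorphic function
cannot vanish on an open piece of $\R^2$, so $F$ is a finite union of analytic arcs and points.

The next example will turn out to be extremal.
\begin{exam}\label{ex:const}
Let $V\neq0$ be constant. Then the quotient in \eqref{eq:Phi} is the product of the factors
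$1-w/((\xi+a)(\bar\xi+b))$. The Fermi curve is the image in $\hT$ of the circle $|k|=\sqrt w$, so it
has length $2\pi\sqrt w$. Using \eqref{eq:c},
\[
\varphi(0)=\lim_{R\to\infty}\Big(\frac w2\log R+\frac14\int_0^{R^2}\log\Big|1-\frac ws\Big|\,ds\Big)
=\frac w4(\log w-1).
\]
\end{exam}

\section{The Ronkin function.}

\subsection{Convexity and growth.}
Let $h$ be the function on $\hT$ with mean zero and $\Delta h=2\pi(\delta_0-1/|\hT|)$. Then
$h(a)+\frac c4|a|^2$ is locally the logarithm of the modulus of a holomorphic function with simple
zeroes on $\Gamma$. Since $|a|^2+|b|^2=4|x|^2+2\Re ab$, Proposition \ref{prop:det} shows that the
$\Gamma$-periodic function
\[
u=\log|\Phi|+h(a)+h(\bar b)+c|x|^2
\]
is locally of the form $\log|f|$ with $f$ holomorphic. Let $\Sigma\subset\C^2/\Gamma$ be the divisor
of zeroes of these functions $f$. Away from $\Sigma_0$ its support is the multiplier curve, and it is
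invariant under $p\mapsto-\bar p$. Its \emph{amoeba} is its image under $p\mapsto x=\Im p$, and its
\emph{Ronkin function} is
\begin{equation}\label{eq:N}
N(x)=\frac1{4\pi}\int_{\hT}u(k+ix)\,dk=\frac12|x|^2+\varphi(x).
\end{equation}
As a function of $p$ this is plurisubharmonic, locally integrable and independent of $k$. Therefore
$N$ is finite and convex.

\begin{lem}\label{lem:growth}
As $|x|\to\infty$ we have $\varphi(x)=\frac w2\log(2|x|)+o(1)$, and the almost everywhere defined
gradient of $\varphi$ tends to $0$ uniformly.
\end{lem}
\begin{proof}
The translation $(a,b)\mapsto(a+\gamma,b)$ moves $k$ by $\gamma/2$ and $x$ by
$x_\gamma=-J\gamma/2$. By Lemma \ref{lem:far} and \eqref{eq:c}, the functions
\[
y\mapsto\tfrac12|y|^2+\varphi(x_\gamma+y)-\tfrac w2\log|\gamma|
\]
converge to $\frac12|y|^2$ in $L^1_{\mathrm{loc}}$. They are convex, since each differs from
$N(x_\gamma+y)$ by an affine function. So they converge locally uniformly, together with their
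subgradients. The points $x_\gamma$ form a lattice and $|\gamma|=2|x_\gamma|$, which gives the lemma.
\end{proof}

The second derivatives of $N$ are measured by $\Sigma$, as in \cite{PasR}.

\begin{lem}\label{lem:hessian}
Let $v\in\R^2$ be a unit vector and let $s=Jv\cdot p$.
\begin{enumerate}
\item The measure $\partial_v^2N$ is half the push-forward, under $p\mapsto x$, of the measure
$\frac i2ds\wedge d\bar s$ on $\Sigma$ $($counted with multiplicity$)$.
\item The derivative of $t\mapsto N(tv)$ jumps at $t=0$ by at least $\frac12\int_F|Jv\cdot dk|$.
\end{enumerate}
\end{lem}
\begin{proof}
Use $\tau=v\cdot p$ and $s$ as local coordinates. On each line $s=\text{const}$ not contained in
$\Sigma$, the Laplacian $\Delta_\tau u$ is $2\pi$ times the counting measure of the zeroes of $f$.
Integrating over $s\in\C$ shows that $\Delta_\tau u$ is $2\pi$ times the measure in (1). Pair this
with a test function of $x$ alone. The derivatives in $k$ integrate to zero over $\hT$, and what
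remains is $4\pi\,\partial_v^2N$. This proves (1).

For (2), integrate over real $s$ only, that is, work on $\{k+itv\}\simeq\hT\times\R$. Here $u$ is
locally integrable, because it is locally bounded above and $N$ is continuous. In the same way we
find that $\frac{d^2}{dt^2}N(tv)$ is half the integral over $s$ of the counting measure of the zeroes,
pushed forward to the $t$-axis. The zeroes with $t=0$ include all points of $F\setminus\{0\}$, and
these contribute $\int_F|ds|$ to that integral.
\end{proof}

\subsection{The amoeba has no holes.}
This is the only place where the sign in Proposition \ref{prop:det}(3) is used.

\begin{prop}\label{prop:full}
Over almost every $x\in\R^2$ there are at least two distinct points of $\Sigma$. In particular, the
amoeba is the whole plane.
\end{prop}
\begin{proof}
Choose a basis $\gamma_1,\gamma_2$ of $\Gamma$. Let $C_0,C_1\subset\hT$ be the circles $\R\gamma_1$
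and $\R\gamma_1+\gamma_2/2$. They cut $\hT$ into two annuli, which are exchanged by $k\mapsto-k$.
Assume $Jx\notin C_0\cup C_1$, which holds for almost every $x$. The torus over $x$ then meets
$\Sigma_0$ in the two points $k=\pm Jx$, one in each annulus.

Suppose $\Sigma$ has no point over $x$. Then $k\mapsto\Phi(k+ix)$ has no zeroes. Near each of the
two points $\pm Jx$ it is a non-vanishing continuous function divided by a local coordinate or its
conjugate. So its winding numbers along $C_0$ and $C_1$ differ by $\pm1$.

On the other hand, $k\mapsto-k$ reflects each $C_m$ and fixes two of its points. At these points
$\Phi>0$. So along one half of $C_m$ the argument of $\Phi$ changes by a multiple of $2\pi$. Since
$\Phi(-k+ix)=\overline{\Phi(k+ix)}$, it changes by the same amount along the other half. Both winding
numbers are therefore even, a contradiction.

Hence there is a point $k+ix\in\Sigma$, and $-k+ix$ is another unless $2k\in\Gamma$. For each of
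these four values of $k$, the plane $k+i\R^2$ is totally real, so $f$ vanishes only on a null subset
of it. This proves the first claim. The second follows because the amoeba is closed.
\end{proof}

\subsection{The Monge-Amp\`ere inequality.}
Fix a smooth radial $\varrho\geq0$, of integral one and supported in the unit disc. Write
$\varrho_\delta(x)=\delta^{-2}\varrho(x/\delta)$ and $N_\delta=N*\varrho_\delta$. Recall that the
Monge-Amp\`ere measure $\mu_N$ of $N$ is the weak limit of $\det D^2N_\delta\,dx$ \cite[\S1.2]{Gut}.

\begin{thm}\label{thm:MA}
For every $\delta>0$ we have $\det D^2N_\delta\geq1$. The measure $\mu_N-dx$ is positive and has
total mass $\pi w$.
\end{thm}
\begin{proof}
At a smooth point of $\Sigma$, with local parameter $\zeta$, write $dp=(\alpha+i\beta)d\zeta$ with
$\alpha,\beta\in\R^2$. The Jacobian of $\zeta\mapsto x$ has modulus $|\det(\alpha,\beta)|$. The measure
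$\frac i2ds\wedge d\bar s$ has density $(Jv\cdot\alpha)^2+(Jv\cdot\beta)^2$, and this is a quadratic
form in $v$ with determinant $\det(\alpha,\beta)^2$. So a point where the Jacobian is non-zero
contributes to the density of the push-forward a positive form $Q_p$ with $\det Q_p=1$.

By Sard's theorem and Proposition \ref{prop:full}, over almost every $x$ there are at least two such
points. Lemma \ref{lem:hessian}(1) now gives $D^2N\geq Q(x)\,dx$, where $Q(x)=\frac12\sum_pQ_p$. The
set of positive forms with determinant at least $1$ is closed, convex, and stable under adding
non-negative forms. So it contains $Q(x)$ for almost every $x$, and hence contains $D^2N_\delta(x)$
for every $x$. This proves the inequality and the positivity of $\mu_N-dx$.

For smooth $\varphi$ we have $\det(I+D^2\varphi)=1+\Delta\varphi+\det D^2\varphi$. Integrating by
parts and letting $\delta\to0$ gives, for any test function $\chi$,
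\[
\int\chi\,(d\mu_N-dx)=\int\varphi\,\Delta\chi
+\frac12\int\big(2\chi_{12}\varphi_1\varphi_2-\chi_{11}\varphi_2^2-\chi_{22}\varphi_1^2\big),
\]
where subscripts denote derivatives. Take $\chi(x)=\chi_0(x/R)$, with $\chi_0\geq0$ radial,
non-increasing and equal to $1$ near the origin, and let $R\to\infty$. By Lemma \ref{lem:growth} the
first integral on the right tends to $\pi w$ and the second tends to $0$.
\end{proof}

\begin{rem}
For the Dirac operator of an immersed torus the Willmore energy is $|T|w$. So the theorem recovers the
Willmore energy from the multiplier curve, whether or not that curve has finite genus.
\end{rem}

\section{Comparison with a constant potential.}\label{sec:comparison}

The function
\[
N_w(\rho)=\int_0^\rho\sqrt{s^2+w}\,ds,\qquad\rho=|x|,
\]
solves $\det D^2N_w=1$ away from the origin and has all its excess mass $\pi w$ at the origin. It is
J\"orgens' solution with an isolated singularity \cite{Jor}. For $w>0$,
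\begin{equation}\label{eq:Nw}
N_w(\rho)=\frac{\rho^2}2+\frac w2\log\frac{2\rho}{\sqrt w}+\frac w4+o(1),\qquad\rho\to\infty.
\end{equation}

\begin{thm}\label{thm:comparison}
For all $x,y\in\R^2$,
\[
N(x+y)-N(x)-x\cdot y\leq N_w(|y|).
\]
\end{thm}
\begin{proof}
Fix $x$, $\delta>0$ and $0<\eps<1$. Define a radial function $\Psi$ by $\Psi(0)=0$ and
\[
\Psi'(\rho)=\Big(\rho^2+w+\eps+\frac\eps{1+\rho^2}\Big)^{1/2}.
\]
It is smooth away from the origin, where
\[
\det D^2\Psi=\Psi'\Psi''/\rho=1-\eps(1+\rho^2)^{-2}<1.
\]
At infinity $\Psi=\frac12\rho^2+\frac12(w+\eps)\log\rho+O(1)$. By Lemma \ref{lem:growth} the function
\[
y\mapsto N_\delta(x+y)-x\cdot y-\Psi(|y|)
\]
tends to $-\infty$, so it attains its maximum. At a maximum with $y\neq0$ we would have
$0\leq D^2N_\delta\leq D^2\Psi$, which contradicts Theorem \ref{thm:MA}. So the maximum is at $y=0$.
Now let $\delta$ and $\eps$ tend to $0$.
\end{proof}

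We use this once with $y$ large and once with $y$ small.

\begin{cor}\label{cor:det}
For every smooth periodic $V$,
\[
\frac1{4\pi}\int_{\hT}\log|\Phi(k)|\,dk\geq\frac w4(\log w-1),
\]
with equality when $V$ is constant.
\end{cor}
\begin{proof}
If $w=0$ then $\Phi=1$, and we read the right hand side as $0$. Otherwise put $x=0$ in Theorem
\ref{thm:comparison}, let $|y|\to\infty$, and use Lemma \ref{lem:growth} and \eqref{eq:Nw}. The case
of equality is Example \ref{ex:const}.
\end{proof}

\begin{thm}\label{thm:fermi}
For every smooth periodic $V$ and every unit vector $v$,
\[
\int_F|Jv\cdot dk|\leq4\sqrt w,\qquad\text{and}\qquad\operatorname{length}(F)\leq2\pi\sqrt w.
\]
Both are equalities when $V$ is constant.
\end{thm}
\begin{proof}
By Theorem \ref{thm:comparison}, $N(tv)-N(0)\leq\sqrt w\,|t|+o(t)$. So the derivative of $N(tv)$ jumps
by at most $2\sqrt w$ at $t=0$, and Lemma \ref{lem:hessian}(2) gives the first inequality. The second
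follows by averaging over $v$, since $|\cos|$ has mean $2/\pi$.
\end{proof}

\begin{rem}
For real $V$ and an energy $E$, apply this to $V-E$. The number of Bloch waves travelling forwards in
the direction $v$, per unit width, is $\frac1{4\pi}\int_F|Jv\cdot dk|$. So the ballistic conductance
per unit width is at most $\frac1\pi\langle(V-E)^2\rangle^{1/2}$, in units of $e^2/h$, whatever the
period and shape of the potential.
\end{rem}

\section{The density of states.}

Let $V:\R^2\to\R$ be a bounded, jointly measurable random function whose law is invariant under
translations by $\Z^2$, and let $H$ be the self-adjoint operator \eqref{eq:H} on $L^2(\R^2,\C^2)$. Let
$\chi$ be the indicator function of the unit square $Q$. The density of states measure is
\[
\nu(I)=\E\tr\big(\chi\,1_I(H)\,\chi\big).
\]
We measure the regularity of $V$ by
\begin{equation}\label{eq:omega}
\omega(t)^2=\frac1{\pi t^2}\int_{|y|\leq t}\E\int_Q|V(z+y)-V(z)|^2\,dz\,dy.
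\end{equation}
By continuity of translation in $L^2$ and dominated convergence, $\omega(t)\to0$ as $t\to0$.

\begin{thm}\label{thm:dos}
For each $M\geq1$ there is a constant $C_M$ such that, whenever $\sup|V|+|E|\leq M$ and $0<\eps<1/2$,
\begin{equation}\label{eq:dos}
\nu([E-\eps,E+\eps])\leq\frac{C_M}{\log(1/\eps)}\Big(1+\int_\eps^1\omega(t)^2\,\frac{dt}t\Big).
\end{equation}
Consequently $\nu$ has no atoms, and any fixed energy is almost surely not an eigenvalue of $H$. If
$\int_0^1\omega(t)^2dt/t<\infty$ then $\nu([E-\eps,E+\eps])=O(1/\log(1/\eps))$ locally uniformly in
$E$.
\end{thm}

We first prove \eqref{eq:dos} for periodic potentials, with a constant independent of the lattice. In
that case we use
\[
\nu(I)=\frac1{|T|}\tr\big(\chi_T1_I(H)\chi_T\big)=\frac1{4\pi^2}\int_{\hT}\tr1_I(H(k))\,dk,
\]
where $\chi_T$ is the indicator of a period cell. In \eqref{eq:omega} we replace $\E\int_Q$ by the
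mean over $T$. The letter $C$ denotes absolute constants.

\subsection{Smooth periodic potentials.}
Let $V$ be real, smooth and periodic, with $|V|\leq1/2$. For $\eta\geq0$ let $\Phi_\eta$ be the
determinant \eqref{eq:Phi} for $q=r=V-i\eta$, and set
\[
L(\eta)=\frac1{4\pi}\int_{\hT}\log|\Phi_\eta(k)|\,dk.
\]
Corollary \ref{cor:det} bounds $L(0)$ from below. For $\eta\geq1$ we can use perturbation theory.

\begin{lem}\label{lem:eta}
For $\eta\geq1$,
\[
\Big|L(\eta)-\frac{\eta^2}4(1-\log\eta^2)-\frac w2\log\eta
-\frac18\sum_\kappa|\hat V_\kappa|^2K(|\kappa|/\eta)\Big|\leq\frac18,
\]
where
\[
K(s)=(s^2+4)\int_0^1\frac{dt}{1+t(1-t)s^2}\qquad\text{satisfies}\qquad0\leq K(s)\leq C\log(2+s).
\]
\end{lem}
\begin{proof}
Let $G=(H_0(k)-i\eta)^{-1}$. On the mode $\xi$ it acts by $(\sigma\cdot u+i\eta)/(|u|^2+\eta^2)$,
where $u=\xi+k$. Put $Y=PGVP$, so that $\|Y\|\leq1/2$. The logarithm of the modulus of the approximant
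in \eqref{eq:Phi} is
\[
c(w-\eta^2)\log R+\sum_{|\xi|\leq R}\log\Big(1+\frac{\eta^2}{|u|^2}\Big)+\log|\det(1+Y)|.
\]
The power series for the logarithm gives
\[
\big|\log\det(1+Y)-\tr Y+\tfrac12\tr Y^2\big|\leq\|Y\|_{S_3}^3
\leq\tfrac14\sum_\xi(|u|^2+\eta^2)^{-3/2}.
\]
Here $\tr Y$ is imaginary, and
\[
\frac12\tr Y^2=\sum_\kappa|\hat V_\kappa|^2\sum_\xi
\frac{u\cdot(u+\kappa)-\eta^2}{(|u|^2+\eta^2)(|u+\kappa|^2+\eta^2)},
\]
with $\xi$ and $\xi+\kappa$ in the disc. As in Proposition \ref{prop:det}, each of these sums
converges uniformly in $k$ once its multiple of $\log R$ has been subtracted. Integration over $\hT$
therefore turns the sums over $\xi$ into integrals over $|u|\leq R$, up to $o(1)$.

These integrals are
\begin{gather*}
\int_{|u|\leq R}\log\Big(1+\frac{\eta^2}{|u|^2}\Big)du=\pi\eta^2\Big(1+\log\frac{R^2}{\eta^2}\Big)+o(1),\\
\int_{|u|\leq R}\frac{u\cdot(u+\kappa)-\eta^2}{(|u|^2+\eta^2)(|u+\kappa|^2+\eta^2)}\,du
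=2\pi\log\frac R\eta-\frac\pi2K(|\kappa|/\eta)+o(1),
\end{gather*}
and $\int(|u|^2+\eta^2)^{-3/2}du=2\pi/\eta$. For the second one, write twice the numerator as the sum
of the two factors of the denominator minus $|\kappa|^2+4\eta^2$, and use
$(\alpha\beta)^{-1}=\int_0^1(t\alpha+(1-t)\beta)^{-2}dt$. Divide by $4\pi$ and add, using
\eqref{eq:c}. The terms in $\log R$ cancel and the stated estimate remains.
\end{proof}

\begin{prop}\label{prop:smooth}
If $V$ is real, smooth and periodic with $|V|\leq1/2$, then for $0<\eps\leq1/3$,
\[
\nu([-\eps,\eps])\leq\frac C{\log(1/\eps)}\Big(1+\sum_\kappa|\hat V_\kappa|^2\log(2+|\kappa|)\Big).
\]
\end{prop}
\begin{proof}
Consider the positive function
\[
g(\lambda)=\log\frac{(\lambda^2+1)^2}{\lambda^2(\lambda^2+2)}
=\log\Big(1+\frac1{\lambda^2(\lambda^2+2)}\Big).
\]
Let $k\notin F\cup\{0\}$ and write $H_R$ for the Hermitian matrix $PH(k)P$. Then
\[
\tr g(H_R)=2\log\frac{|\det(H_R-i)|^2}{|\det H_R|\,|\det(H_R-i\sqrt2)|}.
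\]
In this combination the denominators in \eqref{eq:Phi} cancel. So do the powers of $R$, because
$2(w-1)-w-(w-2)=0$.

The resolvent of $H_0(k)$ is compact, so $H_0(k)+PVP$ converges to $H(k)$ in the norm resolvent
sense. Hence the eigenvalues of $H_R$ converge to those of $H(k)$, and Fatou's lemma gives
\[
\tr g(H(k))\leq2\big(2\log|\Phi_1(k)|-\log|\Phi_0(k)|-\log|\Phi_{\sqrt2}(k)|\big).
\]
Integrating over $\hT$,
\[
\pi\int g\,d\nu\leq2\big(2L(1)-L(0)-L(\sqrt2)\big).
\]
By Corollary \ref{cor:det}, $-L(0)\leq\frac w4(1-\log w)\leq\frac14$. The other two terms are
estimated by Lemma \ref{lem:eta}, with $w\leq1/4$. Finally $g\geq\log(1/3\eps^2)\geq\log(1/\eps)$ on
$[-\eps,\eps]$.
\end{proof}

\subsection{Bounded periodic potentials.}

\begin{prop}\label{prop:rough}
The estimate \eqref{eq:dos} holds for every bounded real periodic $V$, with $C_M$ independent of the
lattice.
\end{prop}
\begin{proof}
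Suppose first that $|V|\leq1/2$, $E=0$ and $\eps\leq1/9$. Set $V'=V*\varrho_\eps$ and mark the
corresponding objects with a prime. Then $V-V'=\dv Z$, where
\[
Z(z)=\int\varrho_\eps(y)\,y\int_0^1V(z-ty)\,dt\,dy,\qquad|Z|\leq\eps/2.
\]
Let $G=(H(k)-i)^{-1}$. We have $\|G\|\leq1$ and $\|(D+k)G\|=\|H_0(k)G\|\leq3/2$, and the same bounds
hold for $G^*$ and $G'$. The resolvent identity and an integration by parts give
$\|G-G'\|\leq3\eps/2$.

Now $|(\lambda-i)^{-1}-i|=|\lambda|(1+\lambda^2)^{-1/2}$. So on the spectral subspace of $H(k)$ for
$[-\eps,\eps]$ we have $\|(G'-i)\psi\|\leq\frac52\eps\|\psi\|$. Since $G'$ is normal, the min-max
principle shows that $H'(k)$ has at least as many eigenvalues in $[-3\eps,3\eps]$ as $H(k)$ has in
$[-\eps,\eps]$. Therefore $\nu([-\eps,\eps])\leq\nu'([-3\eps,3\eps])$.

We apply Proposition \ref{prop:smooth} to $V'$, whose Fourier coefficients are
$\hat\varrho(\eps\kappa)\hat V_\kappa$. Since $\hat\varrho$ is bounded by $1$ and decays rapidly,
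\[
|\hat\varrho(\eps\kappa)|^2\log(2+|\kappa|)\leq
C\Big(1+\int_\eps^11_{\{t|\kappa|\geq1\}}\frac{dt}t\Big).
\]
The mean of $|e^{i\kappa\cdot y}-1|^2$ over $|y|\leq t$ is bounded below when $t|\kappa|\geq1$, so
$\sum_{t|\kappa|\geq1}|\hat V_\kappa|^2\leq C\omega(t)^2$. Together with
$\log(1/3\eps)\geq\frac12\log(1/\eps)$ this gives \eqref{eq:dos} in the present case.

In general put $m=5M$ and $\tilde V(z)=(V(z/m)-E)/m$. Then
\[
\nu([E-\eps,E+\eps])=m^2\tilde\nu([-\eps/m,\eps/m]),\qquad\tilde\omega(t)=\omega(t/m)/m.
\]
The first case applies to $\tilde V$ and $\eps/m$. Since $\omega\leq2M$, the change in the limits of
integration only affects $C_M$.
\end{proof}

\subsection{Stationary potentials.}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
We first recall why local traces are bounded. Let $G=(H-i)^{-1}$. For any bounded compactly supported
$\chi_1$, the Kato-Seiler-Simon inequality \cite[Thm 4.1]{Sim05} puts $\chi_1(H_0-i)^{-1}$ in $S_4$.
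So $\chi_1G\in S_4$, with a bound depending on $V$ only through $M$. If $\chi_1$ is smooth and equal
to $1$ on $Q$ then
\[
\chi G^2=(\chi G)(\chi_1G)+(\chi G)([H,\chi_1]G)G
\]
is Hilbert-Schmidt. Hence $\tr(\chi(1+H^2)^{-2}\chi)$ is bounded in terms of $M$, and the same is true
for every translate of $\chi$.

For an integer $n$, let $V_n$ be the $n\Z^2$-periodic function which agrees with $V$ on $[0,n)^2$. Let
$H_n$, $\nu_n$ and $\omega_n$ be the corresponding objects. Let $f$ be a Schwartz function whose
Fourier transform is supported in $[-\rho,\rho]$. The Dirac equation has propagation speed one. So
$f(H)$ and $f(H_n)$ have the same compression to each unit square of $[0,n)^2$ at distance more than
$\rho$ from the boundary. There are $O(n)$ other squares, so by stationarity and the trace bound
\[
\E\int f\,d\nu_n\to\int f\,d\nu.
\]
Such $f$ approximate any smooth compactly supported function in the norm $\sup(1+\lambda^2)^2|f|$.
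Therefore $\E\nu_n\to\nu$ vaguely.

For $t\leq1$ we also have $\E\,\omega_n(t)^2\leq\omega(t)^2+16M^2t/n$. Apply Proposition
\ref{prop:rough} to $V_n$, take expectations and let $n\to\infty$. This gives \eqref{eq:dos} for the
open interval. The closed interval follows, because the right hand side is continuous in $\eps$.

Since $\omega(t)\to0$, the right hand side of \eqref{eq:dos} tends to $0$ with $\eps$. So
$\nu(\{E\})=0$. Then $1_{\{E\}}(H)\chi=0$ almost surely. By stationarity the same holds for all integer
translates of $\chi$, so $1_{\{E\}}(H)=0$ almost surely.
\end{proof}

\subsection{A comparison with other operators.}\label{subsec:comparison}
In one dimension the Thouless formula identifies the logarithmic potential of the density of states
with the Lyapunov exponent, and Craig and Simon only need to know that this is non-negative.
Corollary \ref{cor:det} plays the same role here, which explains why we obtain their exponent rather
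than the smaller one of Bourgain and Klein. No estimate for an individual solution is involved, and so
the limits of unique continuation do not arise.

The quaternionic structure enters through Proposition \ref{prop:full}, and that proposition fails
without it. For a constant mass term $m\sigma_3$ the multiplier curve is the image of
$p\cdot p=-m^2$, and its amoeba omits the disc $|x|<|m|$. For a constant magnetic field Theorem
\ref{thm:dos} itself fails, because of the Landau levels. I do not know whether it holds in the
presence of a mass term.

Finally, the integral in \eqref{eq:dos} appears because Theorem \ref{thm:comparison} treats all the
excess mass as if it sat at the origin. Perturbation theory suggests that the mode $\hat V_\kappa$
places its share at distance $|\kappa|/2$, where it ought to be harmless. I have not been able to turn
this into an estimate, so it remains open whether the bound $C_M/\log(1/\eps)$ holds for every bounded
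potential.

\end{document}
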